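# The AGM Sketch Is Optimal for Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dynamic graph stream describes an $n$-vertex graph by a sequence of edge insertions and deletions. The standard way to decide whether the final graph is connected is the sketch of Ahn, Guha, and McGregor from 2012, which takes $O(n\log^3 n)$ bits. This much space is known to be necessary for *outputting a spanning forest*. For *deciding connectivity*, it has been an open question whether the truth is $n\log n$, $n\log^3 n$, or something in between. We settle the question with a lower bound of $\Omega(n\log^3 n)$ bits. The bound holds for every randomized one-pass algorithm, on simple graphs, with constant error probability. It also gives tight bounds for $s$–$t$ connectivity and bipartiteness.

## 1 Introduction

***Dynamic graph streaming algorithms*** answer questions about a changing graph without storing it. Starting from the empty graph on $n$ vertices, such an algorithm makes one pass over a sequence of updates of two kinds:

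- $\texttt{Insert}(e)$ adds an edge $e$ that is currently absent.
- $\texttt{Delete}(e)$ removes an edge $e$ that is currently present.

This paper concerns the most basic question in the model, ***connectivity***: is the final graph connected?

Algorithms for this problem rest on one construction, the ***AGM sketch*** [AGM12a]. Each vertex keeps a short linear sketch of its incident edges. Adding the sketches over a set of vertices cancels the edges inside the set, so one can sample an edge that leaves it. With the samplers of [JST11], this finds a spanning forest in $O(n\log^3 n)$ bits. The same idea underlies algorithms for cut and spectral sparsification [AGM12b, KLM+14] and many other problems (see the survey [McG14]).

A spanning forest is far more than the one bit that was asked for. Could an algorithm that only has to say yes or no use less space?

Sun and Woodruff [SW15] showed that connectivity needs $\Omega(n\log n)$ bits, even without deletions. To our knowledge, this is the best previous bound. Nelson and Yu [NY19] proved that outputting a spanning forest needs $\Omega(n\log^3 n)$ bits. Their argument reads information out of the edges of the forest, and it leaves the decision problem open. Yu [Yu21] then settled the decision problem in the *distributed sketching* model, where each vertex sends a referee one message about its own neighborhood: the messages need $\Omega(\log^3 n)$ bits on average.

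Yu's theorem does not by itself apply to streams, because the memory of a streaming algorithm need not split into one piece per vertex. The reduction from streaming algorithms to linear sketches [LNW14] does not give such a splitting either. Moreover, that reduction fails in general for streams with bounded entries, such as simple graphs [KP20].

We show that the AGM sketch is optimal among all streaming algorithms, with no restriction on running time.

**Theorem 1.1.** *Fix $\varepsilon\in(0,1]$. Any one-pass algorithm that decides connectivity with probability at least $2/3$, on dynamic streams of $n$-vertex simple graphs with $O(n^{1+\varepsilon})$ updates, must use $\Omega(n\log^3 n)$ bits of space.*

The same bound holds for $s$–$t$ connectivity, for bipartiteness, and for distinguishing a connected graph from one with $n^{\Omega(1)}$ components. It is tight in each case.

The main step resembles the *obfuscation* idea that Kuszmaul, Liang, and Zhou [KLZ25] developed for dynamic filters. They precede each real batch of keys by a random number of dummy batches. One more batch then barely changes the distribution of the state, so an arbitrary filter can be analyzed as though it were history independent. We precede a small set of real vertices by a random number of decoy vertices. An arbitrary streaming algorithm can then be analyzed as though it kept a separate sketch for each real vertex. The same principle appears in the pinning lemmas of Montanari [Mon08] and Raghavendra and Tan [RT12].

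The argument has three parts. Section 3 proves the lower bound under the assumption that the algorithm is *local*, meaning that it stores one message per vertex. Section 4 uses decoys to remove this assumption. Section 5 extends the result to the other problems. We use only standard facts from probability and information theory.

## 2 Preliminaries

An algorithm has a fixed-length memory and free access to a read-only random tape. Fresh coins can be simulated by storing an $O(\log n)$-bit update counter.

**Definition 2.1 (Dynamic graph streaming algorithms).** A stream is *legal* if it inserts only absent edges and deletes only present edges. A *$B$-bit algorithm* has a state in $\{0,1\}^B$. Each new state is a function of the old state, the update, and the tape. The answer is a function of the final state and the tape. It must be correct with probability at least $2/3$ on every fixed legal stream.

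We identify a graph with its string of bits, one for each pair of vertices. Logarithms are binary unless written $\ln$. We write $H$ for entropy, $I$ for mutual information, and $\mathrm{KL}$ for relative entropy. Pinsker's inequality bounds total variation distance by $\sqrt{(\ln 2)\,\mathrm{KL}/2}$. We use two more standard facts.

**Fact 2.2.** *Let $U_1,\dots,U_N$ be independent. Let $J\subseteq[N]$ be independent of $(U,M)$ and contain each index with probability $p$. Then $I(U_J;M\mid J)\le p\,I(U;M)$.*

Indeed, for each fixed $J$, independence and the chain rule give $I(U_J;M)\le\sum_{j\in J}I(U_j;M\mid U_{<j})$.

**Fact 2.3.** *Let $\beta$ be a uniform bit, and let $\delta$ be the least error probability for guessing $\beta$ from an observation $V$.*

1. *$2\delta$ equals the **overlap** $\sum_v\min_b\Pr[V=v\mid\beta=b]$.*
2. *$2\delta\le H(\beta\mid V)\le2\sqrt\delta$.*
3. *For independent pairs $(\beta_j,V_j)$ with least errors $\delta_j$, the least error $\delta_\oplus$ for guessing $\bigoplus_j\beta_j$ satisfies $1-2\delta_\oplus=\prod_j(1-2\delta_j)$.*

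## 3 Warmup: Lower Bound for Local Sketches

Let $G$ be a uniformly random graph on $[k]$, and let $G_i$ denote the $k-1$ bits at vertex $i$. In this section, we assume that $G$ has been summarized one vertex at a time.

**Definition 3.1 (Local sketch).** A *local sketch of cost $c$* is a tuple $(W,Z_1,\dots,Z_k)$ of finite random variables with the following properties:

- The *public part* $W$ is independent of $G$.
- Given $(W,G)$, the *messages* $Z_i$ are independent, and the law of $Z_i$ depends only on $(W,G_i)$.
- $I(G_i;Z_i\mid W)\le c$ for every $i$.

Bob receives the sketch and a ***hint*** $\Gamma$. The hint is generated from $G$ with fresh randomness. Among other things, it specifies two vertices $x^*,y^*$ and a legal sequence of $O(k^2)$ updates that turns $G$ into a graph $G'$.

**Proposition 3.2.** *There is a constant $\gamma>0$ such that, for all large $u$ and for $k=u(2u^2+u)$, some rule for generating the hint has the following property. For every local sketch of cost $c=\gamma\log^3u$, no function of $(W,Z,\Gamma)$ decides whether $G'$ is connected with probability greater than $0.6$. The same holds for deciding whether $x^*$ and $y^*$ are connected in $G'$.*

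This is a variant of Yu's theorem [Yu21]. We need a new proof because Section 4 requires the sketched graph to be uniformly random. All of the structure must be created afterwards, by updates that Bob knows.

### 3.1 Proof Intuition for Proposition 3.2

Consider one vertex, called a *row*, with a random set $S$ of neighbors among $u$ other vertices, called *columns*. Bob splits the columns into two sides. He deletes most of $S$, leaving a small unknown set $D$ that lies within one side. Which side is it? This is a version of Yu's decision form of the universal relation problem.

The natural strategy is to recover an element of $D$. An element takes $\log u$ bits to name, and there are $\Theta(\log u)$ possible scales for $|D|$. To fail with only polynomially small probability, the row needs $\Theta(\log u)$ attempts per scale. We will show that every message much cheaper than $\log^3u$ leaves Bob with error at least $u^{-0.1}$.

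The columns also send messages. As in [NY19, Yu21], we make these negligible by letting many rows share few columns. The columns then carry too little information to resolve all of the uncertain rows.

Finally, we turn a polynomially small error into a constant one. Two rows attached to opposite sides act as a switch, which either crosses two wires or does not. A chain of switches makes connectivity depend on a parity, as in classical lower bounds for dynamic connectivity [HF98].

### 3.2 Formal Proof of Proposition 3.2

Set $K=\lfloor(\ln u)/40\rfloor$ and $R=K^2$. Define integers $d_0>d_1>\dots>d_{R-1}$ by
$$d_{R-1}=1,\qquad d_r=\lceil e^{1/K}d_{r+1}\rceil .$$
For large $u$, we have $d_0\le Re^{R/K}\le u^{0.1}$.

**Blocks.** Split $[k]$ into $u$ *blocks*, each with $u$ columns and $m=2u^2$ rows. A pair of vertices is *live* if it consists of a row and a column of the same block. All other pairs are *dead*. Independently in each block, do the following.

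1. Put each column in $P_0$ or $P_1$ by a fair coin flip, and write $P=(P_0,P_1)$.
2. Partition the rows uniformly at random into a list of $u^2$ ordered couples. For couple $j$, draw a uniform bit $\beta_j$. Its first row gets *side* $\beta_j$, and its second row gets side $1-\beta_j$.
3. For each row, let $b$ be its side and $S$ its set of neighbors among the block's columns. Draw a uniform *level* $r\in\{0,\dots,R-1\}$ and a uniform $d_r$-subset $D$ of $S\cap P_b$. Put $T=S\setminus D$. If $|S\cap P_b|<d_r$, call the row *degenerate* and take $D=\varnothing$.
4. Choose a uniform couple $J$. Call $\beta_J$ the *switch* of the block.

The hint contains the bits of all dead pairs. For each block, it also contains $P$, the couples, $J$, and the values $(r,T)$ of every row. It does not contain the bits $\beta_j$ or the sets $D$.

**The updates.** Let $(x_g,y_g)$ be the chosen couple of block $g$, and put $x^*=x_1$ and $y^*=y_1$. Bob deletes every edge on a dead pair, and the edges from each row to its set $T$. He then inserts the following edges, all on dead pairs:

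- In each block, a path through $P_0$ and a path through $P_1$.
- For each $g\ge2$, an edge from $x_g$ to $P_0$ of block $g-1$, and an edge from $y_g$ to $P_1$ of block $g-1$.
- A *closing edge* from $y^*$ to $P_0$ of the last block.

An edge to a side goes to the first column of that side, and is omitted if the side is empty.

With probability $1-ke^{-\Omega(u)}$, no row is degenerate. In that case, every row is attached to its own side only. Before the closing edge there are exactly two components, one containing $x^*$ and one containing $y^*$. The component of $x^*$ contains side $P_\chi$ of the last block, where $\chi$ is the parity of all the switches. Hence
$$G'\text{ is connected}\iff x^*\text{ and }y^*\text{ are connected}\iff\chi=0.\tag{1}$$

**A single row.** The following lemma is the main technical step of the section. We prove it in Section 3.3.

**Lemma 3.3.** *Let $u$ be large. Let $S\subseteq[u]$, the partition $P$, and the bit $b$ be uniform and independent, and generate $(r,T)$ as in step 3. Let $Z$ be generated from $S$ alone, with $I(S;Z)\le10^{-5}\log^3u$. Then every guess of $b$ from $(P,r,T,Z)$ errs with probability at least $u^{-0.1}$.*

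Set $\gamma=10^{-5}/200$.

**A single block.** Append the bits of the dead pairs to $W$. For each value $w$ of the enlarged $W$, the live bits are still uniform, and each message depends only on the live bits at its vertex. In particular, the blocks are independent given $w$.

Let $c_i(w)$ be the mutual information between $Z_i$ and the live bits at $i$, given $W=w$. The chain rule gives $\mathbb E\,c_i(W)\le c$. Call a block *cheap* for $w$ if the average of $c_i(w)$ over its rows and the average over its columns are both at most $100c$.

**Claim 3.4.** *Given $W=w$, every guess of the switch of a cheap block, from that block's messages and hint, errs with probability at least $u^{-1/2}$.*

*Proof.* For a row $i$ and a partition $P$, let $o_i(P)$ be the overlap between the laws of $(r,T,Z_i)$ under the two possible sides. Let $\bar o(P)$ be the average of $o_i(P)$ over the rows. At least half of the rows have $c_i(w)\le200c$. For these rows, Lemma 3.3 and Fact 2.3 give $\mathbb E_P\,o_i(P)\ge2u^{-0.1}$. Thus $\mathbb E_P\,\bar o(P)\ge u^{-0.1}$.

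Let $V$ consist of $P$, the couples, and the triples $(r,T,Z_i)$ of all rows. Given $P$ and the list of couples, the bits and triples of different couples are independent. For a couple $(i,i')$, the two laws of its triples are product measures, so their overlap is at least $o_i(P)o_{i'}(P)$. The average of this product over distinct $i,i'$ is at least $\bar o(P)^2-1/m$. By Fact 2.3 and Jensen's inequality,
$$H(\beta_1,\dots,\beta_{u^2}\mid V)\ge u^2\,(u^{-0.2}-1/m).$$

Let $Z_{\rm col}$ be the column messages. Given the live bits, they are independent of each other and of $(\beta,V)$. Therefore
$$I(\beta;Z_{\rm col}\mid V)\le I(\text{live bits};Z_{\rm col})\le\sum_{\text{columns }i}c_i(w)\le100cu.$$
The index $J$ is uniform and independent of all these variables. By subadditivity of entropy,
$$H(\beta_J\mid V,Z_{\rm col},J)\ge u^{-0.2}-\frac1m-\frac{100c}{u}\ge\frac{u^{-0.2}}2 .$$
By Fact 2.3, the error is at least $u^{-0.4}/16\ge u^{-1/2}$. ∎

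**All blocks.** By Markov's inequality, each block fails to be cheap with probability at most $0.02$ over $W$. So with probability at least $0.96$, at least half of the blocks are cheap. For such $w$, Fact 2.3 shows that the least error $\delta_\oplus$ for guessing $\chi$ satisfies
$$1-2\delta_\oplus\le(1-2u^{-1/2})^{u/2}\le e^{-\sqrt u}.$$
Overall, Bob guesses $\chi$ with probability at most $0.52+o(1)$. Together with (1), this proves Proposition 3.2, assuming Lemma 3.3.

### 3.3 Proof of Lemma 3.3

Write $p(z\mid S)$ for the law of the message given $S$, and $p(z)$ for its marginal. Call $S$ *typical* if $u/3\le|S|\le2u/3$.

We first study an *auxiliary experiment* in which the partition is drawn last. Draw $S$, $Z$, $r$, and $b$ as before, and abort if $S$ is not typical. Let $D$ be a uniform $d_r$-subset of $S$, and put $T=S\setminus D$. Place $D$ in $P_b$, and place every other column by a fair coin flip.

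Given $(r,T,z)$, the posterior law $\nu=\nu_{r,T,z}$ of $D$ is proportional to $p(z\mid T\cup D)$ on the $d_r$-subsets of $[u]\setminus T$. Set $\theta=u^{-1/2}$. Call a nonempty set $A$ ***heavy*** for $(r,T,z)$ if
$$\Pr_{D'\sim\nu}[A\subseteq D']>\theta^{|A|}.$$
If $\nu$ is undefined, no set is heavy. Call $D$ ***light*** if it has no heavy subset. This is a form of the spread condition of [ALWZ20].

We show that $D$ is light reasonably often, and that light sets confuse Bob.

**Claim 3.5.** *With probability at least $u^{-0.06}$, the auxiliary experiment does not abort and $D$ is light.*

*Proof.* We use a peeling process modeled on that of Kapralov et al. [KNP+17], with heavy sets in place of sampled elements. Given a typical $S$ and a message $z$, start at level $0$ with a uniform $d_0$-subset $D$ of $S$. At level $i$, do the following.

- If $D$ is light for $(i,S\setminus D,z)$, *halt*.
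- Otherwise, let $A$ be the first heavy subset of $D$ in a fixed order, and put $a=|A|$. If $i+a\ge R$, *overflow*.
- Otherwise, replace $D$ by a uniform $d_{i+a}$-subset of $D\setminus A$, and move to level $i+a$.

The last step is possible because $d_{i+a}\le d_i-a$.

**Overflow is unlikely.** First fix $z$ independently of $S$. Consider starting at level $i$ with a fixed $T$ and a uniform $d_i$-subset $D$ of $[u]\setminus T$. Let $\pi_i$ be the largest overflow probability over all $T$ with $u/3\le|T|+d_i\le2u/3$. Put $\pi_i=1$ for $i\ge R$.

The probabilities $\Pr_\nu[A\subseteq D']$ over all $a$-sets $A$ sum to $\binom{d_i}a$. So there are at most $(d_0/\theta)^a$ heavy $a$-sets. Each lies in $D$ with probability at most $(3d_0/u)^a$. Suppose we condition on $A\subseteq D$ and force the process to peel $A$. Then, given the new $T$, the new $D$ is again a uniform subset of its complement. A union bound over $A$ gives
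$$\pi_i\le\sum_{a\ge1}\kappa^a\pi_{i+a},\qquad\text{where }\kappa=\frac{3d_0^2}{\theta u}\le3u^{-0.3}.$$
Downward induction yields $\pi_i\le(2\kappa)^{R-i}$. Indeed, for $\ell=R-i$,
$$\sum_{a=1}^{\ell-1}\kappa^a(2\kappa)^{\ell-a}+\sum_{a\ge\ell}\kappa^a\le(2\kappa)^\ell(1-2^{1-\ell})+2\kappa^\ell=(2\kappa)^\ell .$$
In particular, $\pi_0\le u^{-R/4}$.

Now use the actual message $Z$. For large $u$, we have $I(S;Z)\le c_0:=(R\log u)/20$. The variable $\Lambda=\log\frac{p(Z\mid S)}{p(Z)}$ has mean $I(S;Z)$. Its negative part has mean at most $\mathbb E\,2^{-\Lambda}\le1$. Hence $\Pr[\Lambda>4(c_0+1)]\le1/4$. On the remaining outcomes, $p(z\mid S)\le2^{4(c_0+1)}p(z)$. So the process overflows with probability at most
$$\tfrac14+2^{4(c_0+1)}u^{-R/4}=\tfrac14+o(1).$$
Since $S$ is typical with probability $1-o(1)$, the process runs and halts with probability at least $1/2$.

**Peeling does not favor any set by much.** Fix $S$, $z$, a level $r$, and a set $D^*\subseteq S$ of size $d=d_r$. We claim that, from level $i\le r$ and any current set containing $D^*$, the process reaches level $r$ with $D=D^*$ with probability at most
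$$\binom{d_i}{d}^{-1}\prod_{l=i}^{r-1}\frac{d_l}{d_l-d}.\tag{2}$$
This is clear for $i=r$. A move from $i$ to $i+a\le r$ retains $D^*$ with probability at most $\binom{d_{i+a}}d/\binom{d_i-a}d$. Also, since $d_i-l\ge d_{i+l}$,
$$\frac{\binom{d_i}d}{\binom{d_i-a}d}=\prod_{l=0}^{a-1}\frac{d_i-l}{d_i-l-d}\le\prod_{l=0}^{a-1}\frac{d_{i+l}}{d_{i+l}-d}.$$
So (2) follows by downward induction on $i$.

Since $d_r/d_l\le e^{-(r-l)/K}$, the product in (2) is at most
$$\prod_{j\ge1}\frac1{1-e^{-j/K}}\le\exp\Big(K\int_0^\infty-\ln(1-e^{-x})\,dx\Big)=e^{K\pi^2/6}\le u^{0.05}.$$
The initial set contains $D^*$ with probability $\binom{d_0}d/\binom{|S|}d$. Therefore the process visits $(r,D^*)$ with probability at most $u^{0.05}/\binom{|S|}d$.

Sum over $r$ and over the light sets $D^*$, and average over $(S,Z)$. This gives
$$\tfrac12\le\Pr[\text{halt}]\le R\,u^{0.05}\Pr[\text{the auxiliary experiment produces a light }D].$$
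The claim follows because $R=O(\log^2u)$. ∎

**Claim 3.6.** *For every rule that guesses $b$ from $(P,r,T,Z)$, with probability at least $u^{-0.06}/3$ the auxiliary experiment does not abort and the guess is wrong.*

*Proof.* Condition on a non-aborting value $(r,T,z)$. Put $d=d_r$, and let $\alpha$ be the $\nu$-mass of the light sets. Define
$$\Phi_b(P)=2^d\sum_{D\text{ light}}\nu(D)\,\mathbf 1[D\subseteq P_b].$$
The conditional probability of the outcome $(b,P)$ is at least $\frac12\,2^{-u}\,\Phi_b(P)$. So every guess errs with probability at least $\frac12\mathbb E\min(\Phi_0,\Phi_1)$, where the expectation is over uniform $P$.

We have $\mathbb E\,\Phi_b=\alpha$. Counting the subsets of $D\cap D'$ gives
$$\mathbb E\,\Phi_b^2=\sum_{D,D'\text{ light}}\nu(D)\nu(D')\,2^{|D\cap D'|}\le\alpha^2+\sum_{D\text{ light}}\nu(D)\sum_{\varnothing\ne A\subseteq D}\theta^{|A|}\le\alpha^2+2d\theta .$$
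Hence $\mathbb E|\Phi_b-\alpha|\le\sqrt2\,u^{-0.2}$, and the conditional error is at least $\alpha/2-\sqrt2\,u^{-0.2}$. Now average over $(r,T,z)$ and apply Claim 3.5. ∎

It remains to return to the experiment of Lemma 3.3. Consider a non-aborting outcome $(S,z,r,b,D,P)$, and put $d=d_r$. Its probability in the original experiment, divided by its probability in the auxiliary one, is
$$\frac{2^{-d}\binom{|S|}d}{\binom{|S\cap P_b|}d}\ge\Big(\frac{|S|}{2|S\cap P_b|}\Big)^d .$$
This is at least $1/2$ unless $|S\cap P_b|>\frac{|S|}2(1+\frac1{2d})$. In the auxiliary experiment, $|S\cap P_b|$ has law $d+\mathrm{Bin}(|S|-d,\frac12)$. Since $|S|\ge u/3$ and $d\le u^{0.1}$, Hoeffding's inequality bounds the probability of the exception by $e^{-\Omega(u^{0.8})}$. So the error in the original experiment is at least
$$\tfrac12\big(u^{-0.06}/3-e^{-\Omega(u^{0.8})}\big)\ge u^{-0.1}.$$
This proves Lemma 3.3. ∎

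## 4 Beyond Locality

We now drop the assumption of locality. We show that any summary of a large random graph, when viewed from a few random vertices, is statistically close to a local sketch.

Let $X$ be a uniformly random graph on $[n]$, and let $M$ be a finite random variable jointly distributed with $X$. Put $\tau=\lfloor n/4\rfloor$. Independently of $(X,M)$, draw a uniform ordering $\sigma=(v_1,\dots,v_n)$ of the vertices, and draw
$$t=t_1+t_2,\qquad t_1,t_2\text{ independent and uniform in }\{0,\dots,\tau-1\}.$$
Call $v_1,\dots,v_t$ the ***decoys***, call $v_{t+1},\dots,v_{t+k}$ the ***core***, and call the remaining vertices the ***background***. Define the following variables.

- $G$ is the subgraph of $X$ induced on the core, with $v_{t+i}$ renamed $i$.
- $Z_i$ is the string of bits between $v_{t+i}$ and the background.
- $C$ consists of $t$, $\sigma$, and all bits at the decoys.
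- $W=(C,M)$.

**Proposition 4.1.** *Suppose that $n\ge20$, $k\le n/2$, and $I(X;M)\le B$. Then the law of $(G,W,Z_1,\dots,Z_k)$ is within total variation distance $9k^2\sqrt B/n$ of the law of a uniform graph on $[k]$ together with a local sketch of cost $10B/n$.*

### 4.1 Proof Intuition for Proposition 4.1

In this sketch, the memory state $M$ belongs to the public part, and the messages are raw edge bits. To see why, suppose that $M$ stores a few random parities of the bits at each vertex. On its own, $M$ says nothing about $G$, because the edges to the background mask every parity. Revealing $Z_i$ removes the mask at vertex $i$ and exposes a few parities of $G_i$. The strings $Z_i$ are also what Bob needs in order to delete the edges between the core and the background.

For a general $M$, the obstacle is interaction between vertices. Reveal the bits at the core vertices one vertex at a time. The first vertex may appear unrelated to $M$, while the last is strongly related to it once the others are known. This mirrors the obstacle in [KLZ25], where a filter may look different before and after a batch of keys has passed through it.

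The remedy is also similar. Revealing $j$ core vertices is just like having $j$ more decoys. Since the number of decoys is random, this shift is hard to notice. So the last core vertex carries almost the same information as the first. We will see that this difference, together with a small term for the edges inside the core, is exactly a relative entropy to a local model.

The argument of [KLZ25] uses a uniform number of dummies and a bound on each individual state. We can only bound the total information over all vertices. This is why $t$ is a sum of two uniform variables: its probability mass function changes by at most $1/\tau^2$ per step.

### 4.2 Formal Proof of Proposition 4.1

For $0\le l<n$, define
$$\Delta_l=I(\text{bits at }v_{l+1};\,M\mid\sigma,\text{ bits at }v_1,\dots,v_l).$$
These numbers are nonnegative, and by the chain rule they sum to $I(X;M)\le B$. Write $Y_i=(G_i,Z_i)$ and $Y=(G,Z_1,\dots,Z_k)$.

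**Obfuscation.** We first compare the information in the whole core with the information at its individual vertices.

**Claim 4.2.** *For each $i$, we have $I(Y_i;M\mid C)\le B/\tau$. Moreover,*
$$I(Y;M\mid C)-\sum_{i=1}^kI(Y_i;M\mid C)\le\frac{k^2B}{2\tau^2}.$$

*Proof.* Given $t$, the tuples $(v_1,\dots,v_t,v_{t+i})$ and $(v_1,\dots,v_t,v_{t+1})$ have the same law. Hence $I(Y_i;M\mid C)=\mathbb E\,\Delta_t$. By the chain rule, $I(Y;M\mid C)=\sum_{j=0}^{k-1}\mathbb E\,\Delta_{t+j}$.

Let $q(l)=\Pr[t=l]$. For every integer $l$, we have $q(l)\le1/\tau$ and $|q(l)-q(l-1)|\le1/\tau^2$. Therefore $\mathbb E\,\Delta_t\le B/\tau$, and
$$\mathbb E\,\Delta_{t+j}-\mathbb E\,\Delta_t=\sum_l\big(q(l-j)-q(l)\big)\Delta_l\le\frac{jB}{\tau^2}.$$
Summing over $j<k$ proves the claim. ∎

**Shared edges.** The strings $Y_i$ overlap, since each pair inside the core belongs to two of them. The next claim accounts for this.

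**Claim 4.3.** *For each $i$, we have $I(G_i;M\mid C)\le\frac{2k}n\cdot\frac B\tau$.*

*Proof.* Condition on $t$, the decoys, their bits, and $v_{t+i}$. Then $Y_i$ consists of $n-t-1\ge n/2$ independent bits. The positions that make up $G_i$ form a uniform $(k-1)$-subset, independent of $(X,M)$. Apply Fact 2.2, average over the conditioning, and use Claim 4.2. ∎

**The local model.** Let $\mu$ be the true law of $(G,W,Z)$. Define another law by
$$\mu'(g,w,z)=2^{-\binom k2}\,\mu(w)\prod_{i=1}^k\mu(z_i\mid w,g_i),$$
where an undefined conditional law is taken to be uniform. Under $\mu'$, the graph is uniform, and the first two conditions of Definition 3.1 hold.

Under $\mu$, given $C$, the string $Y$ consists of $\binom k2+k(n-t-k)$ independent uniform bits. So, with all entropies computed under $\mu$,
$$\begin{aligned}
\mathrm{KL}(\mu\,\|\,\mu')&=\binom k2+\sum_iH(Z_i\mid W,G_i)-H(Y\mid W)\\
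&=I(Y;M\mid C)-\sum_iI(Z_i;M\mid C,G_i)\\
&=I(Y;M\mid C)-\sum_iI(Y_i;M\mid C)+\sum_iI(G_i;M\mid C).
\end{aligned}$$
By Claims 4.2 and 4.3, and since $\tau\ge n/5$, this is at most $23k^2B/n^2$. By Pinsker's inequality, the total variation distance between $\mu$ and $\mu'$ is at most
$$\eta:=3k\sqrt B/n .$$

**The cost of a message.** The law $\mu'$ may give weight to values $(w,g_i)$ that are very unlikely under $\mu$ and have expensive messages. Call $(w,g_i)$ *rare* if $\mu(g_i\mid w)<\frac12\cdot2^{-(k-1)}$. Obtain $\mu''$ from $\mu'$ by making $Z_i$ a fresh uniform string whenever $(W,G_i)$ is rare. This preserves the first two conditions of Definition 3.1.

For each $i$, the rare event has at most half as much probability under $\mu$ as under $\mu'$. So its probability under $\mu'$ is at most $2\eta$. The distance between $\mu$ and $\mu''$ is therefore at most $(2k+1)\eta\le9k^2\sqrt B/n$.

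Finally, mutual information is at most the average relative entropy to any reference law. Taking the uniform law as the reference gives
$$\begin{aligned}
I_{\mu''}(G_i;Z_i\mid W)&\le\sum_{(w,g_i)\text{ not rare}}\mu(w)\,2^{-(k-1)}\;\mathrm{KL}\big(\mu(Z_i\mid w,g_i)\,\|\,\text{uniform}\big)\\
&\le2\,I_\mu(Z_i;M\mid C,G_i)\le\frac{2B}\tau\le\frac{10B}n .
\end{aligned}$$
Thus $\mu''$ is the required local sketch. ∎

### 4.3 Proof of Theorem 1.1

Put $n'=\lceil n^\varepsilon\rceil$ and $N=\lfloor n/n'\rfloor$, so that $Nn'\ge n/2$. Put $u=\lfloor(n')^{1/20}\rfloor$ and $k=u(2u^2+u)\le3(n')^{0.15}$. Suppose for contradiction that there is a $B$-bit algorithm with
$$B\le\frac\gamma{20}\,n\log^3u .$$

**The stream.** Fix $N$ disjoint groups of $n'$ vertices each. The stream has two parts.

1. Alice inserts an independent uniformly random graph on each group, in a fixed order of the pairs.
2. Choose a uniform group $j$, and let $X$ be its graph. Draw the decoys and the core inside this group, and generate the hint $\Gamma$ from the core graph $G$. Bob deletes all edges that leave the core. He then applies the updates specified by $\Gamma$. Finally, he inserts an edge from $x^*$ to every vertex outside the core.

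This is a legal stream with $O(n^{1+\varepsilon})$ updates. Its final graph has the same number of components as $G'$. The vertices $x^*$ and $y^*$ are connected in it exactly when they are connected in $G'$.

**The contradiction.** The law of the stream does not depend on the algorithm's tape. Fix a tape for which the algorithm succeeds with probability at least $2/3$ over the stream. Let $M$ consist of $j$ and the memory state after Alice's part. The graph $X$ is independent of $j$, so Fact 2.2 gives $I(X;M)\le B/N$.

The algorithm's answer is a function of $(W,Z,\Gamma)$. Indeed, $W$ contains the memory state, the location of the core, and the edges from the core to the decoys. The strings $Z_i$ contain all other edges that leave the core.

Apply Proposition 4.1 with $n'$ and $B/N$ in place of $n$ and $B$. It replaces $(G,W,Z)$ by a uniform graph with a local sketch of cost
$$\frac{10B}{Nn'}\le\gamma\log^3u .$$
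The law changes by at most
$$\frac{9k^2\sqrt{B/N}}{n'}=O\big((n')^{-0.2}\log^{1.5}n\big)=o(1)$$
in total variation. Generating $\Gamma$ from $G$ cannot increase this distance. So some function of a local sketch and the hint decides whether $G'$ is connected with probability at least $2/3-o(1)$. This contradicts Proposition 3.2.

Hence $B>\frac\gamma{20}n\log^3u=\Omega(n\log^3n)$. ∎

## 5 Beyond Connectivity

The same construction determines the space complexity of three related problems.

**Corollary 5.1.** *There is a constant $a>0$ such that each of the following problems has space complexity $\Theta(n\log^3n)$ in dynamic streams of simple graphs:*

1. *deciding whether two fixed vertices $s$ and $t$ are connected;*
2. *deciding whether the graph is bipartite;*
3. *distinguishing a connected graph from one with at least $n^a$ components.*

*Proof.* The upper bounds follow by computing spanning forests of the graph and of its bipartite double cover [AGM12a]. We prove the lower bounds.

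For the first problem, add two new vertices $s$ and $t$, and let Bob join them to $x^*$ and $y^*$ respectively. Then repeat Section 4.3, using the last sentence of Proposition 3.2.

For the second problem, we reduce from the first. Replace each vertex $v$ by two adjacent vertices $v_0,v_1$. Replace each update to an edge $vw$ by the same update to $v_0w_1$ and to $v_1w_0$. The resulting graph is bipartite. The vertices $s_0$ and $t_0$ lie in the same class, and they are connected exactly when $s$ and $t$ are. So inserting $s_0t_0$ creates an odd cycle exactly when $s$ and $t$ are connected.

For the third problem, we modify the hint. Assign each block independently and uniformly to one of $h=\lfloor u^{1/4}\rfloor$ chains. With probability $1-o(1)$, every chain has at least two blocks and no row is degenerate; if a chain has fewer than two blocks, the hint specifies no updates. Let $\chi_l$ be the parity of the switches in chain $l$. Add the assignment and all the bits $\chi_l\oplus\chi_1$ to the hint.

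Wire each chain as in Section 3.2, but send its closing edge to side $\chi_l\oplus\chi_1$ of its last block. Then join the vertices $x^*$ of all chains by a path. The resulting graph has one component if $\chi_1=0$, and $h+1$ components otherwise.

Fix $w$ for which at least half of the blocks are cheap. By a Chernoff bound, with probability $1-o(1)$ every chain has at least $u^{3/4}/4$ cheap blocks. Consider Bob's view without the bits $\chi_l\oplus\chi_1$. Given this view, the parities $\chi_l$ are independent. By Claim 3.4 and Fact 2.3, each has expected bias at most $e^{-u^{1/4}/2}$. So their joint law is within expected distance $o(1)$ of uniform.

For a uniform vector, the bits $\chi_l\oplus\chi_1$ are independent of $\chi_1$. Hence Bob again succeeds with probability at most $0.52+o(1)$. The argument of Section 4.3 with $\varepsilon=1$, taking $x^*$ from the first chain, completes the proof. ∎

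## 6 Open Questions

Two questions remain beyond the reach of this proof.

**Higher connectivity.** The AGM sketch decides $\lambda$-edge-connectivity in $O(\lambda n\log^3n)$ bits. What is the exact joint dependence on $\lambda$ and $\log n$ for the decision problem? Proposition 4.1 applies to any summary, so for moderate $\lambda$ the main missing piece is a sharp analogue of Proposition 3.2.

**Nearly linear streams.** The constant in Theorem 1.1 is proportional to $\varepsilon^3$, because all three logarithmic factors come from vertices of polynomial degree. For streams with $n\cdot\mathrm{polylog}\,n$ updates, our argument does not improve on $\Omega(n\log n)$. It would be interesting to determine the optimal space as a function of the stream length.
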